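\documentclass[12pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{A Fano Manifold of Codimension Three and Dimension at Least Seven
Is a Complete Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{$/\!/$ }
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Supp}{Supp}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{stat}{Proposition}
\newtheorem{lemma}[stat]{Lemma}
\newtheorem{cor}[stat]{Corollary}
\newtheorem*{thm}{Theorem}
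\newcommand{\Pf}{\noindent{\bf Proof. }}

\begin{document}
\maketitle
\begin{abstract}
Let $X\subset\PP^{n+3}$ be a complex Fano manifold of dimension $n\geq 7.$
We show that $X$ is a complete intersection. This is Hartshorne's conjecture
for Fano manifolds of codimension three, and the bound on $n$ is sharp. The
same holds if the canonical class of $X$ is trivial and $n\geq 8$ is even.
\end{abstract}

Let $X\subset\PP^N$ be a smooth irreducible complex variety of dimension $n.$
Hartshorne conjectured in \cite{Ha} that $X$ is a complete intersection
whenever $n>2(N-n).$ It is known \cite{La} that in this range (for $n\geq 3$)
the Picard group of $X$ is generated by $\OO_X(1),$ so that $K_X=\OO_X(e)$
for an integer $e.$ The variety is \emph{Fano} if $e<0.$

The conjecture has been proved under various bounds on degrees: for varieties
cut out by quadrics \cite{IR}, for varieties cut out by equations of degree
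at most $N/(2(N-n))$ \cite{BEL}, for $n$ large with respect to the degree and
the codimension (see \cite{ESS} and the references there), and recently for
$\deg X\leq n-1$ \cite{Fe}. Its Fano case is discussed as a separate
conjecture in \cite{IR}. In codimension two this case was settled in 1983 by
Ballico and Chiantini \cite{BC}, who showed that a smooth subvariety of
codimension two in $\PP^N,$ $N\geq 7,$ with $e\leq 0$ is a complete
intersection. They used the rank two bundle associated with such a variety,
and in codimension three no such bundle is available. There the structure
theorem of \cite{BE} gives the conjecture for arithmetically Gorenstein
varieties, but to apply it to a Fano manifold one has to know in advance that
the embedding is projectively normal.

In this paper we settle the Fano case in codimension three.
\begin{thm}
Let $X\subset\PP^{n+3}$ be a smooth irreducible complex variety of dimension
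$n\geq 7.$ Suppose that $X$ is Fano, or that $K_X$ is trivial and $n$ is
even. Then $X$ is a complete intersection.
\end{thm}
The bound $n\geq 7$ is the one conjectured by Hartshorne. It cannot be
lowered, since the Grassmannian $G(2,5)\subset\PP^9$ is a nondegenerate Fano
sixfold of degree $5.$ We also deduce that a globally generated bundle of
rank three on $\PP^N,$ $N\geq 10,$ with $c_1\leq N$ splits, and that the
conjecture holds for nondegenerate varieties of codimension three and degree
at most $3n+1.$ We prove nothing about higher codimension, about varieties of
general type, or about varieties of odd dimension with $K_X$ trivial.

The proof runs as follows. The Cox ring of $X$ is Gorenstein, so its Hilbert
series is symmetric. Together with the Riemann--Roch theorem this produces a
real rational function whose zeros and poles are certain integers and the
Chern roots of the normal bundle and of its exterior square. The bound on
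$K_X$ forces this function either to be constant or to have no critical
values except $0,$ $1$ and $\infty.$ We exclude the second possibility by
looking at the function on the real line. Hence the Cox ring has the Hilbert
series of a complete intersection, and the three equations are then found by
means of multisecant lines.

{\bf Remark on the methods.} Lemma~\ref{secant} is a form of the argument
with multisecant lines through a point which Ran introduced in codimension
two \cite{Ran}. The plan of the last step, in which one compares Hilbert
functions and finds the equations one at a time, each smooth along $X,$
follows Fedorov \cite[Sect.~3 and 4]{Fe}. He obtains the integrality of the
Chern roots and the smoothness from extremal rays of a flag bundle, using his
bound on the degree. The rational functions of Lemma~\ref{belyi} are of the
kind used by Belyi \cite{Be} and studied by means of weighted trees in
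\cite{PZ}.

\section{Preliminaries}

From now on $X\subset\PP^N$ is a smooth irreducible nondegenerate variety of
dimension $n=N-3\geq 7$ and degree $d.$ We denote its normal bundle by $\NN$
and the hyperplane class by $h.$

By the Barth--Larsen theorem \cite{La} the restriction $H^i(\PP^N,\ZZ)\to
H^i(X,\ZZ)$ is bijective for $i\leq n-3,$ in particular for $i\leq 4,$ and
$\Pic X$ is generated by $\OO_X(1).$ Using also the self-intersection
formula, we can write
$$
c_1(\NN)=\sigma h,\qquad c_2(\NN)=\tau h^2,\qquad c_3(\NN)=dh^3
$$
with integers $\sigma$ and $\tau.$ Then $K_X=\OO_X(\sigma-N-1).$ We put
$$
q(t)=d-\tau t+\sigma t^2-t^3=(x_1-t)(x_2-t)(x_3-t)
$$
and call the complex numbers $x_i$ the \emph{Chern roots}. They are nonzero
algebraic integers with sum $\sigma,$ and $c_3(\NN(-k))=q(k)h^3$ for
$k\in\ZZ.$

\begin{lemma}\label{pos}
One has $h^0(\OO_X(1))=N+1,$ $q(1)>0,$ $q(\sigma-2)\leq 0$ and
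$\sigma\geq 4.$
\end{lemma}
\Pf
Zak's theorem \cite[Chap.~II]{Zak} says that a smooth $n$-fold in $\PP^m$ is
linearly normal if $3n>2(m-1).$ For $m=N$ it gives the first claim. For
$m=N-1$ it shows that $X$ cannot be projected isomorphically from a point, so
the secant variety of $X$ is $\PP^N.$ By \cite{FH} the secant variety
coincides with the union of the embedded tangent spaces unless its dimension
is $2n+1.$ So the tangent spaces cover $\PP^N.$

The Euler sequence gives a surjection $\CC^{N+1}\otimes\OO_X\to\NN(-1).$ The
section defined by a nonzero vector $p$ vanishes at the points whose embedded
tangent space contains $[p].$ For a general $p$ this locus is therefore
nonempty and of codimension $3,$ whence $q(1)>0.$ In particular the globally
generated bundle $\NN(-1)$ is nontrivial, so $\sigma-3>0.$

The bundle $\Lambda^2(\NN(-1))$ is globally generated of rank $3$ as well.
Its third Chern class is $h^3$ multiplied by
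$$
\prod_{i<j}(x_i+x_j-2)=\prod_i(\sigma-2-x_i)=-q(\sigma-2),
$$
so this number is nonnegative.
\qed

\medskip
Now we turn to multisecant lines. Let $Y$ be either $\PP^N$ or a hypersurface
which contains $X$ and is smooth along $X.$ Let $r\in\{2,3\}$ be the
codimension of $X$ in $Y$ and $\NN_Y$ the normal bundle of $X$ in $Y.$ If $Y$
is a hypersurface of degree $a,$ then $c(\NN)=(1+ah)c(\NN_Y).$ So in both
cases $c_i(\NN_Y)=\gamma_ih^i$ with integers $\gamma_i,$ and
$\gamma_r=d/\deg Y.$ We put
$$
q_Y(t)=\sum_{i=0}^r\gamma_{r-i}(-t)^i.
$$
Thus $q_Y=q$ for $Y=\PP^N,$ and $q(t)=(a-t)q_Y(t)$ for a hypersurface.

We fix a point $p\in Y\setminus X$ and identify the set of lines through $p$
with $\PP^{N-1}.$ Each of these lines meets $X$ in a finite scheme.

\begin{lemma}\label{secant}
Let $W\subset\PP^{N-1}$ be a closed irreducible subvariety of dimension
$r-1.$ Suppose that every line $\ell\in W$ lies in $Y$ and meets $X$ in a
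scheme of length exactly $k\geq 1.$ Then $q_Y(k)=0.$
\end{lemma}
\Pf
Let $S\to W$ be the $\PP^1$-bundle formed by these lines, $f\colon S\to Y$
the natural map and $H=f^*\OO(1).$ One has $H^r=\deg W.$ The scheme
$Z=f^{-1}(X)$ is finite over the reduced variety $W$ and all its fibers have
length $k.$ Hence it is flat over $W$ and is a Cartier divisor on $S.$ The
class $Z-kH$ is trivial on the fibers and on the section $f^{-1}(p),$ so $Z$
is linearly equivalent to $kH.$

We compute in two ways the degree $\delta$ of the zero-cycle $i^![S],$ where
$i\colon X\to Y$ is the inclusion, a regular embedding. By the excess
intersection formula \cite[Theorem~6.3]{Fu} this cycle equals
$c_{r-1}(f^*\NN_Y/\OO_Z(Z))\cap[Z],$ so
$$
\delta=k\deg W\cdot\sum_{j=0}^{r-1}\gamma_{r-1-j}(-k)^j.
$$
On the other hand, by \cite[Theorems 6.2(a) and 19.2]{Fu} $\delta$ is the
value on $f_*[S]$ of the class $u\in H^{2r}(Y,\ZZ)$ of the regular embedding
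$i.$ This group is generated by $h^r.$ For a hypersurface this is the
Lefschetz theorem, which applies because $\PP^N\setminus Y$ is smooth and
affine and $4<\dim Y.$ Since $u\cap[Y]=[X],$ we get $u=\gamma_rh^r$ and
$\delta=\gamma_r\deg W.$ The two expressions for $\delta$ give $q_Y(k)=0.$
\qed

\medskip
For a nonempty closed subset $T\subset X$ let $\Sigma_k(T)\subset\PP^{N-1}$
be the set of lines through $p$ which meet $T$ and whose intersection with
$X$ has length at least $k.$ The projection from $p$ is finite on $X,$ so
these sets are closed and $\dim\Sigma_1(T)=\dim T.$

\begin{cor}\label{chain}
Suppose that $\dim\Sigma_k(T)\geq r-1,$ that all the lines of $\Sigma_k(T)$
lie in $Y$ and that $q_Y(k)\ne 0.$ Then $\Sigma_{k+1}(T)$ is nonempty and
$$
\dim\Sigma_{k+1}(T)\geq\dim\Sigma_k(T)-(r-1).
$$
\end{cor}
\Pf
Otherwise a general linear subspace of codimension $\dim\Sigma_k(T)-(r-1)$
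misses $\Sigma_{k+1}(T).$ Its intersection with $\Sigma_k(T)$ has an
irreducible component $W$ of dimension $r-1,$ which contradicts
Lemma~\ref{secant}.
\qed

\section{The Hilbert Series of $Cox(X)$}

Let $M$ be the even one of the two numbers $N$ and $N+1.$ The hypothesis of
the theorem on $K_X$ says exactly that
\begin{equation}\label{hyp}
\sigma\leq M,
\end{equation}
and we assume this throughout the section. As $\Pic X$ is generated by
$\OO_X(1),$ the Cox ring of $X$ is
$Cox(X)=\bigoplus_{m\geq 0}H^0(X,\OO_X(m)).$ It is a finite module over the
coordinate ring of $\PP^N,$ so
$$
\sum_{m\geq 0}h^0(\OO_X(m))\,t^m=\frac{P(t)}{(1-t)^{N+1}},\qquad
P(t)=\sum_jk_jt^j\in\ZZ[t].
$$

\begin{stat}\label{gor}
The ring $Cox(X)$ is Gorenstein and $k_{\sigma-j}=-k_j$ for all $j.$ Moreover
$$
P(t)=1+\sum_{j=2}^{\sigma-2}k_jt^j-t^\sigma.
$$
\end{stat}
\Pf
We claim that $H^i(\OO_X(m))=0$ for $0<i<n$ and all $m.$ The Kodaira
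vanishing theorem gives this for $m<0$ and for $m>\sigma-N-1.$ What remains
is the case where $K_X$ is trivial and $m=0.$ Here the Barth--Larsen theorem
and the Hodge decomposition give the claim for $i\leq n-3,$ and Serre duality
then gives it for $i\geq 3.$

Hence $Cox(X)$ is Cohen--Macaulay of dimension $n+1.$ Its canonical module
$\bigoplus_mH^0(K_X(m))$ equals $Cox(X)(\sigma-N-1).$ So the ring is
Gorenstein, and its Hilbert series $\mathcal{H}$ satisfies
$\mathcal{H}(1/t)=(-1)^{n+1}t^{N+1-\sigma}\mathcal{H}(t),$ see
\cite[Sect.~4.4]{BH}. This means that $t^\sigma P(1/t)=-P(t).$ Finally,
$k_0=1,$ and $k_1=0$ by Lemma~\ref{pos}.
\qed

\medskip
For a divisor $D=\sum_\alpha m_\alpha[\alpha]$ on $\CC$ and a polynomial
$\varphi$ we write $\varphi(D)=\sum_\alpha m_\alpha\varphi(\alpha).$ We
associate with $X$ the divisor
$$
D_X=\sum_{j=2}^{\sigma-2}k_j[j]+\sum_{i=1}^3[x_i]-\sum_{i=1}^3[\sigma-x_i].
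$$
It is invariant under complex conjugation, and by Proposition~\ref{gor} it
changes sign under the reflection $t\mapsto\sigma-t.$

\begin{cor}\label{moments}
One has $\varphi(D_X)=0$ for every polynomial $\varphi$ of degree at most
$M.$
\end{cor}
\Pf
A graded free resolution of $Cox(X)$ over the coordinate ring of $\PP^N$
shows that $\ch\OO_X=\sum_jk_je^{-jh}$ in
$H^*(\PP^N,\CC)=\CC[h]/(h^{N+1}).$ The Grothendieck--Riemann--Roch theorem
for the embedding of $X$ gives
$$
\ch\OO_X=dh^3\prod_{i=1}^3\frac{1-e^{-x_ih}}{x_ih}
=1-\sum_ie^{-x_ih}+\sum_ie^{-(\sigma-x_i)h}-e^{-\sigma h}.
$$
The terms $1$ and $-e^{-\sigma h}$ occur in both expressions and cancel.
Comparing the coefficients of $h^m,$ we get the claim for $\varphi=t^m,$
$m\leq N.$ It also holds for $\varphi=(t-\sigma/2)^M,$ because this
polynomial is invariant under the reflection. These polynomials span all the
polynomials of degree at most $M.$
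\qed

\section{Complete Intersections}

We keep the notation of the previous sections and prove the following
proposition.

\begin{stat}\label{main}
If $X$ satisfies \eqref{hyp}, then its Chern roots are integers and $X$ is
the complete intersection of three hypersurfaces of degrees $x_1,x_2,x_3.$
\end{stat}

{\bf Remark.} If a variety as in the theorem is degenerate, then it has
codimension at most two in its linear span. It is then a complete
intersection, either trivially or by the result of \cite{BC} quoted in the
introduction. So the theorem follows from the proposition.

\subsection{Preliminaries}

We need a lemma on rational functions of one variable.

\begin{lemma}\label{belyi}
Let $D=\sum_\alpha m_\alpha[\alpha]$ be a nonzero divisor on $\CC$ which is
invariant under complex conjugation. Suppose that $\Supp D$ has at most $M+2$
points and that $\varphi(D)=0$ whenever $\deg\varphi\leq M.$ Then
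\begin{itemize}
\item[\rm(i)] $\Supp D$ has exactly $M+2$ points;
\item[\rm(ii)] the multiplicities at two consecutive points of
$\RR\cap\Supp D$ have opposite signs;
\item[\rm(iii)] a real point of multiplicity $\pm1$ is either the smallest or
the largest point of $\RR\cap\Supp D.$
\end{itemize}
\end{lemma}
\Pf
Put $\rho(t)=\prod(t-\alpha)^{m_\alpha}$ and $R(t)=\prod(t-\alpha),$ both
products being over $\Supp D.$ These functions have real coefficients. Near
infinity
$$
\frac{\rho'(t)}{\rho(t)}=\sum_\alpha\frac{m_\alpha}{t-\alpha}
=\sum_{m\geq0}\Bigl(\sum_\alpha m_\alpha\alpha^m\Bigr)t^{-m-1}
=O(t^{-M-2}).
$$
The left hand side is a nonzero polynomial divided by $R,$ and
$\deg R\leq M+2.$ Hence $\deg R=M+2,$ which is (i), and
\begin{equation}\label{logder}
\rho'/\rho=\mu/R
\end{equation}
for a real constant $\mu\ne0.$ Taking residues, we get
$m_\alpha=\mu/R'(\alpha),$ which gives (ii).

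Suppose that (iii) fails at a point $\alpha.$ Replacing $D$ by $-D$ if
necessary, we may assume that $m_\alpha=1.$ Let $\alpha_-<\alpha<\alpha_+$ be
consecutive points of $\RR\cap\Supp D.$ By (ii) both $\alpha_-$ and
$\alpha_+$ are poles of $\rho.$ The derivative $\rho'$ has no zeros between
them: at $\alpha$ because this is a simple zero of $\rho,$ and elsewhere by
\eqref{logder}. So $\rho$ maps the interval $(\alpha_-,\alpha_+)$ bijectively
onto $\RR,$ and the inverse map is real analytic. It extends to a holomorphic
map $g$ with $\rho\circ g=\mathrm{id}$ on a neighborhood of $\RR$ in $\CC.$
We choose the neighborhood so that its intersections with the upper and the
lower half-planes are connected.

By \eqref{logder} all the critical points of $\rho\colon\PP^1\to\PP^1$ lie in
$\Supp D\cup\{\infty\},$ and $\rho(\infty)=1$ because $\sum m_\alpha=0.$ Thus
$\rho$ is an unramified covering over $\CC\setminus\{0,1\}.$ The two open
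half-planes are simply connected and contained in this set, so $g$ extends to
each of them, and hence to all of $\CC.$ Then the connected covering
$\rho^{-1}(\CC\setminus\{0,1\})\to\CC\setminus\{0,1\}$ has a section, and
$\deg\rho=1.$ This is impossible, since $\rho$ has two distinct poles.
\qed

\subsection{The Chern Roots of $X$}

\begin{lemma}\label{roots}
If $X$ satisfies \eqref{hyp}, then $x_1,x_2,x_3$ are integers not less than
$2,$ and $P(t)=(1-t^{x_1})(1-t^{x_2})(1-t^{x_3}).$
\end{lemma}
\Pf
First we show that $D_X=0.$ Assume the contrary. Let $J$ be the set of
integers $j\ne\sigma/2$ with $2\leq j\leq\sigma-2.$ The number of its
elements is even and at most $\sigma-3\leq M-3,$ so it is at most $M-4.$ The
multiplicity of $D_X$ at $\sigma/2$ is zero, because $D_X$ changes sign under
the reflection. Hence
$$
\Supp D_X\subset J\cup\{x_1,x_2,x_3,\sigma-x_1,\sigma-x_2,\sigma-x_3\},
$$
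and the set on the right has at most $M+2$ elements. By
Corollary~\ref{moments} we can apply Lemma~\ref{belyi}.

Part (i) of that lemma shows that the inclusion is an equality, that $J$ has
$M-4\geq 6$ elements, and that the six points $x_i,$ $\sigma-x_i$ are
distinct and lie outside $J\cup\{\sigma/2\}.$ In particular $2$ and
$\sigma-2$ belong to $J$ and so to $\Supp D_X,$ the multiplicity at $2$ is
$k_2,$ and $q(2)\ne0.$ The multiplicities at $x_i$ and at $\sigma-x_i$ are
$1$ and $-1.$

By part (iii) at most two of these six points are real. So the real cubic $q$
has exactly one real root, say $x_3,$ and for real $t$ the sign of $q(t)$ is
that of $x_3-t.$ Lemma~\ref{pos} now gives $x_3\leq\sigma-2,$ and the
inequality is strict since $x_3\notin J.$ Thus $x_3$ is not the largest real
point of $\Supp D_X,$ and by (iii) it is the smallest one. So $x_3<2,$ and
the real points of $\Supp D_X$ are $x_3,$ then the elements of $J,$ then
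$\sigma-x_3.$ Part (ii), applied to $x_3$ and $2,$ gives $k_2<0.$ Therefore
$$
h^0(\OO_X(2))=\binom{N+2}{2}+k_2<\binom{N+2}{2},
$$
and $X$ lies on a quadric $Q.$

Choose a point $p\notin Q.$ As $q(1)q(2)\ne0$ and $n\geq4,$ two applications
of Corollary~\ref{chain} with $Y=\PP^N$ and $T=X$ give a line through $p$
meeting $X$ in a scheme of length at least $3.$ This line lies in $Q,$ which
contradicts the choice of $p.$ So $D_X=0.$

Suppose now that some $x_i$ is not one of the integers $2,\dots,\sigma-2.$ As
$D_X=0,$ it must equal $\sigma-x_l$ for some $l.$ If $l\ne i,$ then the third
root is zero, which is false. If $l=i,$ then $x_i=\sigma/2$ is a rational
algebraic integer, and it lies between $2$ and $\sigma-2$ because
$\sigma\geq4.$ This contradicts the choice of $x_i.$ So all the roots are
among these integers, and the equality $D_X=0$ says that
$$
P(t)=1-\sum_it^{x_i}+\sum_it^{\sigma-x_i}-t^\sigma=\prod_i(1-t^{x_i}).
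$$
\qed

\subsection{Proof of the Proposition}

Let $a\leq b\leq c$ be the Chern roots. By Lemma~\ref{roots} they are
integers, $a\geq 2,$ and $h^0(\OO_X(m))$ is the Hilbert function of a
complete intersection of type $(a,b,c).$ Also $d=abc$ and
$a+b+c\leq M\leq n+4.$ We shall use the inequalities
\begin{equation}\label{room}
2a\leq n,\qquad a+b\leq n.
\end{equation}
The second one follows from $a+b+c\leq n+4$ if $c\geq4,$ and from $n\geq7$ if
$c\leq3.$ The first one follows from the second.

\medskip
\emph{The first equation.} Since $h^0(\OO_X(a))<h^0(\OO_{\PP^N}(a)),$ there
is a nonzero form $F$ of degree $a$ vanishing on $X.$ We claim that the
hypersurface $Y=\{F=0\}$ is smooth along $X.$

Let $T\subset X$ be the zero locus of the section of $\NN^*(a)$ defined by
$F,$ and suppose that $T\ne\emptyset.$ Then $\dim T\geq n-2.$ Indeed,
otherwise $T$ would have pure codimension $3$ and would support a nonzero
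effective cycle of class $c_3(\NN^*(a))=-q(a)h^3=0.$ Choose a point $p$ with
$F(p)\ne0.$ We have $q(k)\ne0$ for $1\leq k<a,$ and $\dim T\geq2(a-1)$ by
\eqref{room}. Applying Corollary~\ref{chain} to $\PP^N$ for $k=1,\dots,a-1,$
we find a line $\ell\in\Sigma_a(T).$

At a point $y\in\ell\cap T$ the local equation of $Y$ lies in $\mm_y\II_X.$
So the order of vanishing of $F|_\ell$ at $y$ is greater than the length of
$\ell\cap X$ at $y,$ and at the other points of $\ell\cap X$ it is at least
that length. Altogether $F|_\ell$ has at least $a+1$ zeros. Hence it is zero,
contrary to $F(p)\ne0.$ This proves the claim.

We note that a complete intersection $V$ which contains $X$ and is smooth
along $X$ is integral. Indeed, every component of $V$ meets $X,$ because
$2n\geq N,$ and $X$ is connected and lies in the smooth locus. So $V$ is
irreducible and generically reduced, and it has no embedded points. In
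particular $Y$ is integral. We also have $q_Y(t)=(b-t)(c-t).$

\medskip
\emph{The second equation.} The space of forms of degree $b$ modulo the
multiples of $F$ has dimension greater than $h^0(\OO_X(b)).$ So there is a
form $G$ of degree $b$ which vanishes on $X$ but not on $Y.$ We claim that
$Y'=\{F=G=0\}$ is smooth along $X.$

Let $T\subset X$ be the zero locus of the section of $\NN_Y^*(b)$ defined by
$G,$ and suppose that $T\ne\emptyset.$ This bundle has rank $2,$ so by
\eqref{room}
$$
\dim T\geq n-2\geq2(a-1)+(b-a).
$$
Choose a point $p\in Y$ with $G(p)\ne0.$ Applying Corollary~\ref{chain} to
$\PP^N$ for $k=1,\dots,a-1,$ we see that $\Sigma_a(T)$ is nonempty and of
dimension at least $b-a.$ On a line of $\Sigma_a(T)$ the form $F$ has at
least $a+1$ zeros, one of them being $p.$ So all these lines lie in $Y.$ As
$q_Y(k)\ne0$ for $a\leq k<b,$ we can apply Corollary~\ref{chain} to $Y$ for
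these $k$ and find a line $\ell\in\Sigma_b(T)\subset\Sigma_a(T).$

At a point $y\in\ell\cap T$ the local equation given by $G$ lies in
$\mm_y\II_X+\II_Y,$ and $\ell\subset Y.$ As above, it follows that $G|_\ell$
has at least $b+1$ zeros, contrary to $G(p)\ne0.$ Thus $Y'$ is smooth along
$X,$ and therefore integral.

\medskip
\emph{The third equation.} The space of forms of degree $c$ modulo the prime
ideal $(F,G)$ has dimension $h^0(\OO_X(c))+1.$ So some form $H$ of degree $c$
vanishes on $X$ but not on $Y'.$ Then $\{F=G=H=0\}$ is a complete
intersection of dimension $n$ and degree $abc=d$ containing $X.$ Being
unmixed, it equals $X$ as a scheme.
\qed

\subsection{Two Consequences}

\begin{cor}
A smooth irreducible nondegenerate variety $X\subset\PP^{n+3}$ of dimension
$n\geq7$ and degree $d\leq3n+1$ is a complete intersection.
\end{cor}
\Pf
A general curve section of $X$ is a smooth nondegenerate curve in $\PP^4$
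whose genus $g$ satisfies $2g-2=d(\sigma-5).$ Castelnuovo's bound gives
$6g\leq(d-2)(d-3).$ Hence $\sigma\leq(d+10)/3<n+4,$ and $X$ is Fano.
\qed

\begin{cor}
A globally generated vector bundle $\EE$ of rank at most $3$ on $\PP^N,$
$N\geq10,$ with $c_1(\EE)\leq N$ is a direct sum of line bundles.
\end{cor}
\Pf
We use induction on the rank, the case of rank one being trivial. If a
general section of $\EE$ has no zeros, then the quotient of $\EE$ by it
splits by induction, and so does $\EE.$ Otherwise its zero locus $X$ is
smooth, of codimension equal to the rank, and connected, since any two
components would meet. It is Fano by adjunction. So it is a complete
intersection by the theorem or by \cite{BC}, and its normal bundle $\EE|_X$
is isomorphic to $\FF|_X$ for a sum $\FF$ of line bundles on $\PP^N.$

Put $\GG=\FF^*\otimes\EE,$ so that $H^1(X,\GG(m))=0$ for all $m.$ Let
$V'\subset V$ be two consecutive members of the chain of complete
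intersections from $X$ to $\PP^N,$ with $V'$ cut out in $V$ by a form of
degree $s,$ and suppose that $H^1(V',\GG(m))=0$ for all $m.$ Then the maps
$H^1(V,\GG(m-s))\to H^1(V,\GG(m))$ are surjective. These groups vanish for
$m\ll0,$ as $V$ is Cohen--Macaulay of dimension at least two, so they vanish
for all $m.$ In particular the sections of $\GG$ extend from $V'$ to $V.$
Thus the isomorphism $\FF|_X\to\EE|_X$ extends to a map $\FF\to\EE.$ Its
determinant is a nonzero constant, because $c_1(\FF)=c_1(\EE),$ so it is an
isomorphism.
\qed

\end{document}
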